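\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tc}{tc}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}{Remark}

\begin{document}

\title{Secret Sharing Requires Superlinear Shares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an explicit access structure on $n$ parties for which every secret-sharing scheme, linear or not, has shares of average length $\Omega(n\log n/(\log\log n)^2)$, even when the secret is one bit. For a weighted threshold structure with random tie-breaking, the bound improves to $\Omega(n\log n/\log\log n)$. The best previous bound for any access structure was $\Omega(n)$ (Williamson 2026), and Csirmaz (Journal of Cryptology 1997) showed that the polymatroid axioms cannot give more.
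\end{abstract}

\section{Introduction}\label{sec:intro}
This paper compares the true size of the shares in a secret-sharing scheme with what the rank axioms of matroid theory can prove about it. The axioms never yield a bound that is more than linear in the number of parties. We show that the true size can be superlinear.

\paragraph{Secret-sharing schemes.}
In a secret-sharing scheme, each of $n$ parties receives a share of a secret. Certain sets of parties, which form the access structure, can recover the secret, and the other sets learn nothing about it. Every monotone access structure has a scheme~\cite{ISN}, but the known general constructions have exponentially long shares, e.g., of length $1.5^{n+o(n)}$~\cite{AN}. Exponential length is necessary for linear schemes~\cite{PR}, and Beimel conjectured that it is necessary for all schemes (see~\cite{Bei}). Proving lower bounds for unrestricted schemes is a central problem of the area.

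\paragraph{Secret-sharing matroids.}
A scheme is ideal if every share is as short as the secret. Brickell and Davenport~\cite{BD} proved that the joint entropies in an ideal scheme form the rank function of a matroid. The matroids obtained in this way have resisted description. Seymour~\cite{Sey} showed that the V\'amos matroid is not among them, so schemes obey constraints that the rank axioms miss. Ben-Efraim~\cite{BE} showed that some of them are not algebraic, so algebraic dependence does not account even for the ideal schemes.

\paragraph{The polymatroid method.}
The joint entropies of a general scheme form a polymatroid. Equivalently, they satisfy Shannon's inequalities. Capocelli et al.~\cite{CDGV} used this to show that shares must sometimes be $50\%$ longer than the secret. Csirmaz found access structures in which some share is $\Omega(n/\log n)$ times as long as the secret~\cite{Cs97}, and others in which the shares together are $\Omega(n^2/\log n)$ times as long~\cite{Cs96}. These bounds stood for three decades, until Williamson~\cite{Wil} improved them to $\Omega(n)$ and $\Omega(n^2)$.

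Williamson's bounds exhaust the method: Csirmaz~\cite{Cs97} had shown that it cannot give more than $n$ for one share, or $n^2$ in total. Beimel and Orlov~\cite{BO} showed that a linear ceiling remains if one adds all information inequalities in at most five variables.

\paragraph{Short secrets.}
Some other arguments apply when the secret is a single bit. Threshold schemes need shares of length $\Omega(\log n)$, by work of Kilian and Nisan (see~\cite{CCX}) and of Bogdanov, Guo and Komargodski~\cite{BGK}. Gay, Kerenidis and Wee~\cite{GKW} and Applebaum et al.~\cite{AARV} proved lower bounds for the related problem of conditional disclosure of secrets, by turning a short scheme into a short communication protocol. Larsen and Simkin~\cite{LS} used an encoding argument to prove an exponential bound for schemes whose reconstruction functions have short descriptions. For unrestricted schemes, such protocols and descriptions are exponentially longer than the shares, and the resulting bounds are weaker than Csirmaz's.

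\paragraph{Our results.}
We construct an explicit access structure on $n$ parties for which the total length of the shares is
$$\Omega\left(\frac{n^2\log n}{(\log\log n)^2}\right)$$
in every scheme (Corollary~\ref{cor:explicit}). We also give a weighted threshold structure for which almost every way of breaking ties requires total length
$$\Omega\left(\frac{n^2\log n}{\log\log n}\right)$$
(Corollary~\ref{cor:random}). In both cases the average share has superlinear length. To our knowledge, no superlinear bound was known for any access structure, explicit or not.

The bounds hold for a one-bit secret, and hence for every secret with at least two values. They allow an error of $(\log n)^{-9}$ in both reconstruction and privacy, and a superlinear bound survives a small constant error (Corollary~\ref{cor:constant}). They count bits and, unlike polymatroid bounds, do not grow with the length of the secret.

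\paragraph{Organization.}
Section~\ref{sec:prelim} defines schemes, polymatroids, and a way of hiding shares in lists. Section~\ref{sec:known} collects the known facts that we use. Section~\ref{sec:main} contains the construction, the main theorem and its corollaries. Three lemmas are proved separately in Section~\ref{sec:proofs}.

\paragraph{Notation.}
Logarithms are to base 2, and $[k]=\set{1,\dots,k}$. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and $H_2$ for the binary entropy function. All random variables take finitely many values. The restriction of a tuple $q$ to a set $x$ of indices is $q_x$. A tuple of parties also stands for the set of its entries, and in the argument of a rank function we write $XY$ for $X\cup Y$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Secret-Sharing Schemes}
An {\em access structure} on a finite set $E$ of parties is a family $\Gamma$ of subsets of $E$ that is closed under taking supersets. Its members are called {\em authorized}. We allow a scheme to publish a value at no cost, which only strengthens a lower bound.

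\begin{definition}
A {\em scheme} is a pair of distributions $\mu_0,\mu_1$, one for each value of the secret, on tuples $(\xi_*,(\xi_e)_{e\in E})$. Here $\xi_*$ is the {\em public value}, and the {\em share} $\xi_e$ lies in a finite set $\Xi_e$. For $X\subseteq E$, put $\xi_X=(\xi_*,(\xi_e)_{e\in X})$. The scheme is an {\em $\eps$-scheme} for $\Gamma$ if
\begin{enumerate}
\item for every $X\in\Gamma$ there is a $\set{0,1}$-valued function $\Rec_X$ with $\mu_\sigma[\Rec_X(\xi_X)\neq\sigma]\leq\eps$ for $\sigma=0,1$,
\item for every $X\notin\Gamma$, the laws of $\xi_X$ under $\mu_0$ and $\mu_1$ have total variation distance at most $\eps$.
\end{enumerate}
The {\em total size} of the scheme is $\sum_{e\in E}\log|\Xi_e|$.
\end{definition}

The usual perfect schemes have $\eps=0$ and a constant public value. We extend $\Rec_X$ arbitrarily to tuples of probability zero. Unless stated otherwise, the secret $s$ is a uniform bit and the shares are drawn from $\mu_s$.

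\subsection{Polymatroids}
A {\em polymatroid} on $E$ is a monotone submodular function $h\colon 2^E\to\mathbb{R}$ with $h(\emptyset)=0$. Write
$$h(X|C)=h(XC)-h(C),\qquad h(X;Y|C)=h(X|C)-h(X|YC).$$
The second expression is symmetric and monotone in $X$ and $Y$, lies between $0$ and $h(X)$, and satisfies the chain rule $h(X;YZ|C)=h(X;Y|C)+h(X;Z|YC)$. Every scheme defines a polymatroid $h(X)=H(\xi_X|\xi_*)$, and $\sum_e h(e)$ is at most its total size.

\begin{definition}
The {\em total correlation} of a tuple $p=(p_1,\dots,p_u)$ of parties over a set $C$ is
$$\tc(p|C)=\sum_{j=1}^u h(p_j|C)-h(p|C)=\sum_{j=1}^u h(p_j;p_1\cdots p_{j-1}|C).$$
\end{definition}

\begin{example}\label{ex:linear}
If $h$ is the rank function of a matroid $M$, then $\tc(p|C)$ is the nullity of $p$ in $M/C$. In a linear scheme over $\F_2$, it is the number of independent linear relations between the shares of $p$, once $\xi_C$ is known.
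\end{example}

\subsection{Hiding Values in Lists}
\begin{definition}\label{def:hide}
Let $\nu$ be a distribution, $z$ a value in its support, and $J\in[N]$. To {\em hide} $z$ at position $J$ of a $\nu$-list of length $N$ is to form a random list $\Lambda$ with $\Lambda(J)=z$, whose other $N-1$ entries are independent samples from $\nu$.
\end{definition}

When several values are hidden, the samples used in different lists are independent.

\section{Some Known Results}\label{sec:known}
\paragraph{The ceiling.}
We state Csirmaz's limitation~\cite{Cs97} for comparison only.
\begin{theorem}\label{th:ceiling}
Let $\Gamma$ be an access structure on a set $E$ of $n$ parties, with $\emptyset\notin\Gamma$. There is a polymatroid $h$ on $E\cup\set{s}$ such that $h(s|X)=0$ for $X\in\Gamma$, $h(s|X)=1$ for all other $X\subseteq E$, and $h(e)\leq n$ for every $e\in E$.
\end{theorem}

\paragraph{Guessing a bit.}
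The following facts are standard; see~\cite{CT}.
\begin{lemma}\label{lem:info}
Let $X,V$ be random variables, and let $s$ be a random bit.
\begin{enumerate}
\item For every distribution $\nu$, we have $I(X;V)\leq\Ex_X\KL(\mathrm{law}(V|X)\,\|\,\nu)$.
\item (Pinsker) The total variation distance between $\mu$ and $\nu$ is at most $\sqrt{\KL(\mu\|\nu)}$.
\item If $\beta$ is the least probability of error in guessing $s$ from $V$, then $2\beta\leq H(s|V)\leq H_2(\beta)$.
\item If $s$ is uniform, then $\beta=\frac12\sum_v\min_{\sigma}\Pr[V=v|s=\sigma]$.
\end{enumerate}
\end{lemma}

\paragraph{Codes.}
\begin{lemma}\label{lem:code}
If $k=40\ell$, there are $2^{18\ell}$ subsets of $[2k]$ of size $k$, any two of which have at most $7k/8$ common elements.
\end{lemma}
Indeed, $H_2(1/8)<0.55$, so the Gilbert--Varshamov bound gives $2^{0.45k}$ words $c\in\set{0,1}^k$ at pairwise distance at least $k/8$. Take the sets $\set{2i-c_i: i\in[k]}$.

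\paragraph{Soft covering.}
A long list says little about the value hidden in it. This is the soft covering principle of Wyner~\cite{Wyn} (see also Cuff~\cite{Cuff}). We need a version for several lists, and prove it in Section~\ref{sec:proofs} by the usual second moment argument.
\begin{lemma}\label{lem:cover}
Let $\mu_0,\mu_1$ be distributions on the support of a product distribution $\nu_1\times\dots\times\nu_k$, let $N_1,\dots,N_k$ be positive integers, and let $0<\gamma\leq 1/k$. Draw $z$ from $\mu_\sigma$, and hide each $z_j$ at an independent uniform position of a $\nu_j$-list of length $N_j$. Let $\tilde\mu_\sigma$ be the joint law of the $k$ lists, and put
$$g_\sigma=\Pr_{z\sim\mu_\sigma}\big[\mu_\sigma(z_j|z_{<j})\leq\gamma N_j\nu_j(z_j)\text{ for all }j\big].$$
Then $\sum_\Lambda\min(\tilde\mu_0(\Lambda),\tilde\mu_1(\Lambda))\geq g_0g_1-2\sqrt{2k\gamma}$.
\end{lemma}

\section{Access Structures that Require Superlinear Shares}\label{sec:main}
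Our access structures are weighted thresholds with a rule for breaking ties. We choose a random set $C$ whose weight is $k$ below the threshold, where $k$ is of order $\log\log n$, and a random tuple $p$ of $2k$ further parties of weight 1. The proof compares two estimates of $\tc(p|C)$.

The upper estimate uses only the polymatroid axioms. If the total size is $S$, then $\tc(p|C)$ is $O(k^2S/n^2)$ on average.

The lower estimate is of order at least $\log n$. To see the idea, consider a linear scheme. Every set of $k$ parties of $p$ that completes $C$ to an authorized set gives a linear relation between the secret and their shares. If $\tc(p|C)$ is small, then by Example~\ref{ex:linear} most of these relations follow from the others. We will show that a hard tie-breaking rule prevents the other relations from indicating whether a given set is authorized. So they reveal the secret to unauthorized sets as well. In a general scheme we replace each relation by a table, which records the values of a reconstruction function on lists in which the shares are hidden. Small total correlation lets us choose lists that are long enough to hide the shares, and short enough that the tables cannot encode the rule.

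\paragraph{A family of access structures.}
From now on $L$ is a sufficiently large integer, and asymptotic notation refers to $L\to\infty$. Put
$$m=2^L,\qquad \ell=\lceil\log L\rceil,\qquad w=2^\ell,\qquad k=40\ell,\qquad T=w^{18},\qquad\theta=m^2/2.$$
Thus $L\leq w<2L$ and $2k\leq w$, and both $T$ and $2^k$ are bounded by fixed powers of $L$. The set $E$ has at most $3m$ parties, and consists of
\begin{enumerate}
\item a set $P$ of $m$ parties of weight 1, which we identify with $\F_2^L$,
\item groups $Y_1,\dots,Y_{\lfloor m/\ell\rfloor}$, each with $\ell$ parties of weights $1,2,4,\dots,2^{\ell-1}$,
\item groups $Z_1,\dots,Z_{\lfloor m/(2L)\rfloor}$, each with $2L$ parties of weights $1,2,4,\dots,2^{2L-1}$.
\end{enumerate}
A {\em rule} is any function $\varphi\colon 2^P\to\set{0,1}$. Writing $\wt(X)$ for the total weight of $X$, we define
$$\Gamma_\varphi=\set{X\subseteq E:\ \wt(X)>\theta,\ \text{ or }\ \wt(X)=\theta\text{ and }\varphi(X\cap P)=1}.$$
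All weights are positive, so $\Gamma_\varphi$ is an access structure.

The next lemma is the upper estimate. Balancing a growing chain of parties against subsets of a small group is Csirmaz's idea~\cite{Cs96,Cs97}. We use groups of two sizes, because the groups $Z_i$ alone would cost us a factor of about $\log m$.

\begin{lemma}\label{lem:window}
There is a random pair $(C,p)$, with $C\subseteq E$, such that
\begin{enumerate}
\item $\wt(C)=\theta-k$ and $|C\cap P|\leq m/4-k$,
\item given $C$, the tuple $p=(p_1,\dots,p_{2k})$ is uniform among tuples of distinct elements of $P\setminus C$,
\item every polymatroid $h$ on $E$ with $\sum_e h(e)\leq S$ satisfies $\Ex\tc(p|C)\leq 200k^2S/m^2$.
\end{enumerate}
\end{lemma}

\paragraph{Unpredictable rules.}
We need rules whose value on $k$ random parties cannot be guessed from messages that each depend on only $7k/8$ of these parties.

\begin{definition}\label{def:unp}
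A random rule $\varphi$ is {\em $\kappa$-unpredictable} if the following holds. Let $B,Q\subseteq P$ be disjoint, with $|Q|\geq 3m/4$. Let $I_1,\dots,I_T\subseteq[k]$ have size at most $7k/8$. Let $M_{t,r}$, for $t\in[T]$ and $r\in P^{I_t}$, be random variables jointly distributed with $\varphi$, each of entropy at most $2^{\kappa+1}$. We call them {\em messages}. Then the average of
$$H\big(\varphi(B\cup q)\,\big|\,M_{1,q_{I_1}},\dots,M_{T,q_{I_T}}\big)$$
over all $k$-tuples $q$ of distinct elements of $Q$ is at least $1-m^{-1/20}$.
\end{definition}

For $A\subseteq P$, let $\varphi_A$ be the rule with $\varphi_A(X)=1$ if and only if $\sum_{v\in X}v\in A$. This is a form of the generalized addressing function, and the first part of the next lemma adapts the lower bound of Babai, G\'al, Kimmel and Lokam~\cite{BGKL} for it.

\begin{lemma}\label{lem:unp}
\begin{enumerate}
\item If $A$ is a uniformly random subset of $P$, then $\varphi_A$ is $(L/16)$-unpredictable.
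\item If $\varphi$ is uniform on a set containing at least a $2^{-m}$ fraction of all rules, then $\varphi$ is $(kL/16)$-unpredictable.
\end{enumerate}
\end{lemma}

Lemmas~\ref{lem:window} and~\ref{lem:unp} are proved in Section~\ref{sec:proofs}. We can now state the main theorem.

\begin{theorem}\label{th:main}
Let $L$ be sufficiently large, let $L/16\leq\kappa\leq L^2$, and let $\eps=L^{-9}$. Let $\varphi$ be a $\kappa$-unpredictable random rule. If, for every value of $\varphi$, the structure $\Gamma_\varphi$ has an $\eps$-scheme of total size at most $S$, then
$$S\geq 10^{-6}\,\frac{\kappa\, m^2}{k^2}.$$
\end{theorem}

\begin{proof}
Fix such a scheme for each value of $\varphi$. Draw $(C,p)$ as in Lemma~\ref{lem:window}, independently of $\varphi$, and compute $\tc(p|C)$ in the polymatroid of the scheme for $\Gamma_\varphi$. Put
$$\tau=1+\Ex\tc(p|C),\qquad \Delta=\left\lfloor\frac{\kappa}{161\ell}\right\rfloor.$$
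It suffices to prove that $\tau+k>\ell\Delta/8$, since then Lemma~\ref{lem:window} gives
$$200k^2S/m^2\geq\tau-1\geq\kappa/1288-O(\ell)\geq\kappa/2000.$$
So assume, towards a contradiction, that
\begin{equation}\label{eq:assume}
\tau+k\leq\ell\Delta/8.
\end{equation}
In particular, $\tau\leq\kappa\leq w^2$.

Call a vector $\alpha$ of $2k$ non-negative integers a {\em profile} if $\sum_j\alpha_j\leq\ell$. The number of profiles is $\binom{81\ell}{\ell}\leq(81\mathrm{e})^\ell\leq w^8$. A profile determines list lengths $N_j=2^{(\alpha_j+2)\Delta}$, and
\begin{equation}\label{eq:lengths}
N_1N_2\cdots N_{2k}\leq 2^{(\ell+4k)\Delta}\leq 2^\kappa.
\end{equation}
Unequal lengths are needed because a few shares may carry most of the correlation. Having drawn $\varphi$, $C$ and $p$, we continue as follows.
\begin{enumerate}
\item Draw a uniform profile $\alpha$, and put $W=(C,p,\alpha)$.
\item Draw a uniform bit $s$, and share it by the scheme for $\Gamma_\varphi$. For $e\in P\setminus C$, let $\nu_e$ be the law of $\xi_e$ in this scheme, conditioned on the value of $\xi_C$ that was drawn, but not on $s$.
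\item Draw independent uniform positions $J_j\in[N_j]$, and put $J=(J_1,\dots,J_{2k})$.
\item For every $j\in[2k]$ and every $e\in P\setminus C$, hide $\xi_e$ at position $J_j$ of a $\nu_e$-list $\Lambda_{j,e}$ of length $N_j$.
\end{enumerate}

Let $x_1,\dots,x_T\subseteq[2k]$ be the sets of Lemma~\ref{lem:code}. For $t\in[T]$ and a tuple $q=(q_j)_{j\in x_t}$ of distinct elements of $P\setminus C$, the set $C\cup q$ has weight exactly $\theta$. If it is unauthorized, define the {\em table} $D_{t,q}$ to be the symbol $\bot$. Otherwise, let $D_{t,q}$ be the function
$$\prod_{j\in x_t}[N_j]\to\set{0,1},\qquad (i_j)_{j\in x_t}\mapsto\Rec_{C\cup q}\big(\xi_C,(\Lambda_{j,q_j}(i_j))_{j\in x_t}\big).$$
Notice that $p$ plays no part in the construction of $s$, $J$, the lists and the tables. The tables that it selects are $D_t:=D_{t,p_{x_t}}$. We also put
$$V_t=(W,J_{x_t},D_1,\dots,D_{t-1}).$$

One identity will be used twice. For fixed $\varphi$, $C$ and $p$, let
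$$\Theta=\sum_{j=1}^{2k}H(\xi_{p_j}|\xi_C)-H(\xi_{C\cup p}|s,\xi_C).$$
Then $\Theta=\tc(p|C)+I(s;\xi_{C\cup p}|\xi_C)$, and so
\begin{equation}\label{eq:theta}
\Theta+I(s;\xi_C)=\tc(p|C)+I(s;\xi_{C\cup p})\leq\tc(p|C)+1.
\end{equation}

We first find a table that adds almost nothing to the earlier ones.

\begin{claim}\label{cl:redundant}
There is $t\in[T]$ with $I(s;D_t|V_t)\leq w^{-16}$.
\end{claim}
\begin{proof}
Let $\Lambda=(\Lambda_{j,p_j})_{j\in[2k]}$, and for the moment fix $\varphi$ and $W$. Compare the law of $\Lambda$ given $(s,J,\xi_C)$ with the law under which all entries are independent and those of the $j$th list have law $\nu_{p_j}$. The two differ only in the joint law of the entries at the positions $J_j$. Their relative entropy is therefore that of $(\xi_{p_j})_j$, given $(s,\xi_C)$, with respect to $\prod_j\nu_{p_j}$. Its mean is $\Theta$. By Lemma~\ref{lem:info}(1), $I(s,J;\Lambda|\xi_C)\leq\Theta$. Also $I(s,J;\xi_C)=I(s;\xi_C)$, so \eqref{eq:theta} gives
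$$I(s,J;\xi_C,\Lambda)\leq\tc(p|C)+1.$$

Now let $\varphi$ and $W$ vary. The tables $D_1,\dots,D_T$ are functions of $(W,\varphi,\xi_C,\Lambda)$, and $(s,J)$ is independent of $\varphi$ given $W$. Hence
\begin{align*}
\sum_{t=1}^T I(s;D_t|V_t)&\leq\sum_{t=1}^T I(s,J;D_t|W,D_1,\dots,D_{t-1})\\
&=I(s,J;D_1,\dots,D_T|W)\leq I(s,J;\xi_C,\Lambda|W,\varphi)\leq\tau.
\end{align*}
The claim follows from $\tau/T\leq w^{-16}$.
\end{proof}

Fix this $t$, and write $V=V_t$, $X=C\cup p_{x_t}$ and $R=[2k]\setminus x_t$. Let $f=\varphi(X\cap P)$, so that $f=1$ exactly when $X$ is authorized. The next claim says that the pair $(s,V)$ has almost the same law whether $X$ is authorized or not.

\begin{claim}\label{cl:blind}
For every event $\mathcal{E}$ determined by $(s,V)$ and each $c\in\set{0,1}$,
$$\left|\Pr[\mathcal{E}\text{ and }f=c]-\tfrac12\Pr[\mathcal{E}]\right|\leq m^{-1/40}.$$
\end{claim}
\begin{proof}
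Fix $C$, $\alpha$ and $p_R$. This does not change the law of $\varphi$. Put $B=C\cap P$ and $Q=P\setminus(B\cup p_R)$, so that $|Q|\geq 3m/4$. The tuple $q=p_{x_t}$ is uniform among tuples of distinct elements of $Q$. It is independent of the collection consisting of $\varphi$, $s$, $J$ and all the tables $D_{t',q'}$.

We apply Definition~\ref{def:unp}, identifying $x_t$ with $[k]$. For $t'<t$, let $I_{t'}=x_{t'}\cap x_t$. Let $M_{t',r}=D_{t',q'}$, where $q'$ agrees with $r$ on $I_{t'}$ and with $p$ on $x_{t'}\cap R$. If this $q'$ is not a tuple of distinct elements of $P\setminus C$, let the message be constant. Let $I_t=\emptyset$, with the single message $(s,J)$. For $t'>t$, take $I_{t'}=\emptyset$ and a constant message. By \eqref{eq:lengths}, every message has entropy at most $2^{\kappa+1}$.

For each $q$, the messages selected by $q$ determine $(s,V)$. Averaging over $q$, and then over $C$, $\alpha$ and $p_R$, all of which are part of $V$, we get $H(f|s,V)\geq 1-m^{-1/20}$. The difference $1-H(f|s,V)$ is the relative entropy of $(f,s,V)$ with respect to the law in which $f$ is replaced by an independent uniform bit. Now apply Pinsker's inequality.
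\end{proof}

For $c\in\set{0,1}$, define
$$\beta_c=\min_\psi\Pr[\psi(V)\neq s\text{ and }f=c],$$
where $\psi$ ranges over all $\set{0,1}$-valued functions. Claim~\ref{cl:blind} implies that
\begin{equation}\label{eq:close}
|\beta_0-\beta_1|\leq 2m^{-1/40}=o(w^{-8}),\qquad\Pr[f=0]=\tfrac12+o(1).
\end{equation}
We will bound $\beta_1$ from above using reconstruction, and $\beta_0$ from below using privacy.

\begin{claim}\label{cl:correct}
$\beta_1=o(w^{-8})$.
\end{claim}
\begin{proof}
If $f=1$, then $D_t(J_{x_t})=\Rec_X(\xi_X)$. The event $f=1$ depends only on $(\varphi,C,p)$, so given this event, $D_t(J_{x_t})$ differs from $s$ with probability at most $\eps$. The table $D_t$ determines $f$. Therefore, by Lemma~\ref{lem:info}(3),
\begin{align*}
I(s;D_t|V)&\geq I(s;D_t|V,f)\\
&\geq\Pr[f=1]\big(H(s|V,f=1)-H(s|V,D_t,f=1)\big)\geq 2\beta_1-H_2(\eps).
\end{align*}
The left side is at most $w^{-16}$, and $H_2(\eps)=O(L^{-9}\log L)=o(w^{-8})$.
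\end{proof}

\begin{claim}\label{cl:private}
$\beta_0\geq(\frac18-o(1))\,w^{-8}$.
\end{claim}
\begin{proof}
Fix a function $\psi$. Until the last step, also fix values of $\varphi$, $C$ and $p$ for which $f=0$, and let $\mu_0,\mu_1$ be the scheme for $\Gamma_\varphi$. For a value $v$ of $\xi_X$, put $\lambda(v)=\min(\mu_0(v),\mu_1(v))$. Since $X$ is unauthorized, $\sum_v\lambda(v)\geq 1-\eps$.

If $\mu_\sigma(v)>0$, let $z^\sigma=(z^\sigma_j)_{j\in R}$ have the law of $(\xi_{p_j})_{j\in R}$ under $\mu_\sigma$, given $\xi_X=v$. The value $v$ includes $\xi_C$ and so determines the distributions $\nu_e$. Define
$$\iota_j^\sigma=\log\frac{\mu_\sigma(z_j^\sigma\,|\,v,z^\sigma_{<j})}{\nu_{p_j}(z_j^\sigma)}\qquad(j\in R).$$
When $\lambda(v)>0$, take $z^0$ and $z^1$ independent, and put
$$\Phi_j=\max(\iota_j^0,0)+\max(\iota_j^1,0),\qquad\Phi=\sum_{j\in R}\Phi_j.$$

We begin by bounding $\Phi$. If $\sigma$ is uniform and $v$ is drawn from $\mu_\sigma$, the mean of $\sum_j\iota_j^\sigma$ is
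$$\sum_{j\in R}H(\xi_{p_j}|\xi_C)-H(\xi_{C\cup p}|s,\xi_X).$$
Adding the non-negative quantity $\sum_{j\in x_t}H(\xi_{p_j}|\xi_C)-H(\xi_X|s,\xi_C)$ turns this into $\Theta$. So by \eqref{eq:theta} the mean is at most $\tc(p|C)+1$. The negative part of each $\iota_j^\sigma$ has mean at most 1, because $a\log(b/a)\leq b$ for $0<a\leq b$. Since $|R|=k$ and $\lambda(v)\leq\mu_\sigma(v)$, we obtain
\begin{equation}\label{eq:phi}
\sum_v\lambda(v)\,\Ex[\Phi|v]\leq 2\big(\tc(p|C)+1+k\big).
\end{equation}

Next we show that the random profile has a fair chance of giving lists that are long enough. Let $g_\sigma(v,\alpha)$ be the probability, given $v$, that $\iota_j^\sigma\leq(\alpha_j+1)\Delta$ for all $j\in R$. Whenever $\Phi\leq\ell\Delta$, some profile satisfies these inequalities for both values of $\sigma$: take $\alpha_j=\lfloor\Phi_j/\Delta\rfloor$ for $j\in R$, and $\alpha_j=0$ otherwise. There are at most $w^8$ profiles. By the independence of $z^0,z^1$ and Markov's inequality,
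\begin{equation}\label{eq:good}
\Ex_\alpha\big[g_0(v,\alpha)g_1(v,\alpha)\big]\geq w^{-8}\Pr[\Phi\leq\ell\Delta\,|\,v]\geq w^{-8}\left(1-\frac{\Ex[\Phi|v]}{\ell\Delta}\right).
\end{equation}

Now fix $\alpha$ as well. Given $\xi_X$ and the lists $(\Lambda_{j,p_j})_{j\in R}$, one can generate $V$ without knowing $s$: draw $J_{x_t}$, hide the shares $\xi_{p_j}$ for $j\in x_t$, and compute the tables $D_1,\dots,D_{t-1}$. So $\psi(V)$ errs at least as often as the best guess of $s$ from $\xi_X$ and these lists. For each $v$ with $\lambda(v)>0$, apply Lemma~\ref{lem:cover} to the laws of $z^0$ and $z^1$ with $\gamma=2^{-\Delta}$, noting that $\gamma N_j=2^{(\alpha_j+1)\Delta}$. Since $\Delta=\Omega(L/\ell)$, we have $\gamma\leq 1/k$ and $\delta:=\sqrt{2k\gamma}=o(w^{-8})$. By Lemma~\ref{lem:info}(4),
$$\Pr[\psi(V)\neq s\,|\,\varphi,C,p,\alpha]\geq\frac12\sum_v\lambda(v)\,g_0(v,\alpha)g_1(v,\alpha)-\delta.$$
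Averaging over $\alpha$, and using \eqref{eq:good} and \eqref{eq:phi}, we get
$$\Pr[\psi(V)\neq s\,|\,\varphi,C,p]\geq\frac{1}{2w^8}\left(1-\eps-\frac{2(\tc(p|C)+1+k)}{\ell\Delta}\right)-\delta.$$

Finally, sum over the values of $(\varphi,C,p)$ with $f=0$, weighted by their probabilities. As total correlation is non-negative,
$$\Pr[\psi(V)\neq s\text{ and }f=0]\geq\frac{1}{2w^8}\left((1-\eps)\Pr[f=0]-\frac{2(\tau+k)}{\ell\Delta}\right)-\delta.$$
By \eqref{eq:assume} and \eqref{eq:close}, the expression in parentheses is at least $\frac14-o(1)$.
\end{proof}

For large $L$, Claims~\ref{cl:correct} and~\ref{cl:private} contradict \eqref{eq:close}. So \eqref{eq:assume} is false, and Theorem~\ref{th:main} follows.
\end{proof}

\paragraph{An explicit access structure.}
The random set $A$ of Lemma~\ref{lem:unp} can be supplied by the parties themselves. Add to $E$ a party $e_v$ of weight 0 for each $v\in\F_2^L$. Let $\Gamma^{(L)}$ consist of the sets $X$ such that
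$$\wt(X)>\theta,\qquad\text{or}\qquad\wt(X)=\theta\ \text{ and }\ e_v\in X\text{ for }v=\sum_{u\in X\cap P}u.$$
This is an access structure on at most $4m$ parties. In the corollaries below, $n$ is sufficiently large and $L$ is the largest integer with $4\cdot 2^L\leq n$. We bring the number of parties up to $n$ by adding parties that have no effect on authorization.

\begin{corollary}\label{cor:explicit}
For $\eps\leq(\log n)^{-9}$, every $\eps$-scheme for $\Gamma^{(L)}$ has total size $\Omega(n^2\log n/(\log\log n)^2)$. In particular, some share has length $\Omega(n\log n/(\log\log n)^2)$.
\end{corollary}
\begin{proof}
Take such a scheme, of total size $S$. For $A\subseteq P$, add the shares of the parties $e_v$ with $v\in A$ to the public value, and discard the other shares outside $E$. The result is an $L^{-9}$-scheme for $\Gamma_{\varphi_A}$ of total size at most $S$. By Lemma~\ref{lem:unp}(1), Theorem~\ref{th:main} applies with $\kappa=L/16$, and gives $S=\Omega(m^2L/\ell^2)$.
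\end{proof}

\begin{corollary}\label{cor:random}
For all but a $2^{-m}$ fraction of the rules $\varphi$, every $\eps$-scheme for $\Gamma_\varphi$ with $\eps\leq(\log n)^{-9}$ has total size $\Omega(n^2\log n/\log\log n)$.
\end{corollary}
\begin{proof}
Consider the rules that have an $L^{-9}$-scheme of total size at most $10^{-8}m^2L/k$. If they formed at least a $2^{-m}$ fraction of all rules, a uniformly random one of them would be $(kL/16)$-unpredictable by Lemma~\ref{lem:unp}(2). This contradicts Theorem~\ref{th:main}.
\end{proof}

\begin{corollary}\label{cor:constant}
Every $\frac1{24}$-scheme for $\Gamma^{(L)}$ has total size $\Omega(n^2\log n/(\log\log n)^5)$.
\end{corollary}
\begin{proof}
We reduce the error by the standard method of~\cite{SV}; see also~\cite{AARV}. Given an $\eps$-scheme, write the secret as the sum modulo 2 of two random bits, and share these independently. The reconstruction error is now at most $2\eps$, and the privacy error at most $\eps^2$. Repeat this three times and reconstruct by majority. We obtain a $12\eps^2$-scheme of six times the size.

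Starting from $\eps=1/24$, after $j$ rounds the error is at most $2^{-2^j}$. So we reach error $(\log n)^{-9}$ while multiplying the size by $O((\log\log n)^{\log 6})$. Since $\log 6<3$, the result follows from Corollary~\ref{cor:explicit}.
\end{proof}

\begin{remark}
Our bounds exceed the ceiling of Theorem~\ref{th:ceiling} by a factor of almost $\log n$, and remain far from the conjectured exponential bound. The gain is only logarithmic because the size of a table is exponential in the total correlation. We also do not obtain a superlinear bound on the ratio between share length and secret length for long secrets. In that setting, Applebaum and Arkis~\cite{AA} showed that arbitrary tie-breaking at a fixed unweighted threshold costs only a constant ratio, which suggests that other access structures would be needed.
\end{remark}

\section{Proofs of Lemmas \ref{lem:cover}, \ref{lem:window} and \ref{lem:unp}}\label{sec:proofs}

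\begin{proof}[Proof of Lemma \ref{lem:cover}]
Let $\nu=\prod_j\nu_j$. Let $\nu^*$ be the law of lists $\Lambda=(\Lambda_1,\dots,\Lambda_k)$ whose entries are all independent, those of $\Lambda_j$ having law $\nu_j$. Expectations in this proof are taken under $\nu^*$. For $i\in\prod_j[N_j]$, write $\Lambda(i)=(\Lambda_j(i_j))_j$. The density of $\tilde\mu_\sigma$ with respect to $\nu^*$ is the average over $i$ of $\mu_\sigma(\Lambda(i))/\nu(\Lambda(i))$.

Fix $\sigma$. Let $\mu'$ agree with $\mu_\sigma$ on the event defining $g_\sigma$, and vanish elsewhere. Put $\rho_i=\mu'(\Lambda(i))/\nu(\Lambda(i))$, and let $F_\sigma$ be the average of the $\rho_i$. Then $F_\sigma$ is at most the density above, and $\Ex F_\sigma=g_\sigma$.

For $K\subseteq[k]$ we have
$$\mu'(z)\leq\prod_{j\in K}\gamma N_j\nu_j(z_j)\cdot\prod_{j\notin K}\mu_\sigma(z_j|z_{<j}),$$
where conditional laws after a prefix of probability zero are chosen arbitrarily. Sum over the coordinates outside $K$, from the last to the first. This shows that the marginals on $K$ satisfy $\mu'_K\leq\nu_K\prod_{j\in K}\gamma N_j$.

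Suppose that $i$ and $i'$ agree exactly on $K$. If $K=\emptyset$, then $\rho_i$ and $\rho_{i'}$ are independent. Otherwise they are independent given the common entries, so
$$\Ex[\rho_i\rho_{i'}]=\sum_{z_K}\frac{\mu'_K(z_K)^2}{\nu_K(z_K)}\leq\prod_{j\in K}\gamma N_j.$$
The fraction of such pairs $(i,i')$ is at most $\prod_{j\in K}N_j^{-1}$. Therefore
$$\Var F_\sigma\leq\sum_{K\neq\emptyset}\gamma^{|K|}=(1+\gamma)^k-1\leq 2k\gamma.$$
It follows that the sum in the lemma is at least
\[
\Ex\min(F_0,F_1)\geq\min(g_0,g_1)-\Ex|F_0-g_0|-\Ex|F_1-g_1|\geq g_0g_1-2\sqrt{2k\gamma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:window}]
Choose the following uniformly and independently: an ordering $\pi_1,\dots,\pi_m$ of $P$, integers $0\leq b<m/8$ and $0\leq y<w$, an index $1\leq i\leq\lfloor m/\ell\rfloor$, and one of the groups $Z_1,Z_2,\dots$, which we call $Z$. Put
$$B_j=\set{\pi_1,\dots,\pi_j},\qquad Y=Y_i,\qquad Y^-=Y_1\cup\dots\cup Y_{i-1}.$$
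Let $Y'$ be the subset of $Y$ of weight $w-1-y$. Let $Z'$ be the subset of $Z$ of weight $\theta-k-b-i(w-1)$, which exists because this number lies between $0$ and $m^2-1$. Define
$$G=Y^-\cup Z',\qquad C=B_{b+y}\cup G\cup Y',\qquad p_j=\pi_{b+y+j}\quad(j\in[2k]).$$
Each group $Y_j$ has weight $w-1$, so $\wt(C)=\theta-k$. Also $|C\cap P|<m/8+w$. This gives the first property, and the second holds because the ordering is uniform. For the third, the important point is that $G$ does not depend on $y$.

Let $a=\pi_m$. Subadditivity of $h$ and the inequality $L\leq w$ give
\begin{equation}\label{eq:sizes}
\Ex h(a)\leq S/m,\qquad\Ex h(Y)\leq 2\ell S/m,\qquad\Ex h(Z)\leq 4wS/m.
\end{equation}
Given $C$ and $p_1,\dots,p_{j-1}$, the parties $p_j$ and $a$ have the same law. Hence
\begin{equation}\label{eq:one}
\Ex\tc(p|C)=\sum_{j=1}^{2k}\Ex h(a;p_1\cdots p_{j-1}|C)\leq 2k\,\Ex h(a;p|C).
\end{equation}
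By the chain rule,
\begin{equation}\label{eq:two}
h(a;p|C)\leq h(a;pY|B_{b+y}G)=h(a;p|B_{b+y}G)+h(a;Y|B_{b+y+2k}G).
\end{equation}

We first average over $y$. Let $O=B_{b+2w}\setminus B_b$. For $U=\set{a}$ and for $U=Y$, put $d_j(U)=h(U;\pi_{j+1}|B_jG)$. These numbers are non-negative, do not depend on $y$, and satisfy
$$\sum_{j=b}^{b+2w-1}d_j(U)=h(U;O|B_bG).$$
The first term on the right of \eqref{eq:two} is $\sum_{j=b+y}^{b+y+2k-1}d_j(a)$. The second has the same mean as $d_{b+y+2k}(Y)$, as we see by exchanging $a$ with $\pi_{b+y+2k+1}$. Since $2k\leq w$, all these indices lie between $b$ and $b+2w-1$. Thus
\begin{equation}\label{eq:three}
\Ex h(a;p|C)\leq\frac{2k}{w}\,\Ex h(a;O|B_bG)+\frac1w\,\Ex h(Y;O|B_bG).
\end{equation}

Next we remove $Z'$ from the conditioning. For both choices of $U$,
$$h(U;O|B_bG)\leq h(U;OZ|B_bY^-)=h(U;O|B_bY^-)+h(U;Z|B_{b+2w}Y^-).$$
We bound the terms on the right by summing over one index, with all other choices fixed.
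\begin{enumerate}
\item Expand $h(U;O|B_bY^-)$ into terms $h(U;\pi_{j+1}|B_jY^-)$. Each term occurs for at most $2w$ values of $b$, and the sum of all these terms over $j$ is at most $h(U)$. So $\Ex h(U;O|B_bY^-)\leq 16w\,\Ex h(U)/m$.
\item The term $h(a;Z|B_{b+2w}Y^-)$ has the same mean as $h(\pi_{b+2w+1};Z|B_{b+2w}Y^-)$, whose sum over $b$ is at most $h(Z)$. So its mean is at most $8\,\Ex h(Z)/m$.
\item The sum of $h(Y;Z|B_{b+2w}Y^-)$ over $i$ is at most $h(Z)$. So its mean is at most $2\ell\,\Ex h(Z)/m$.
\end{enumerate}
Together with \eqref{eq:sizes}, these give
$$\Ex h(a;O|B_bG)\leq\frac{48wS}{m^2},\qquad\Ex h(Y;O|B_bG)\leq\frac{40\ell wS}{m^2}=\frac{kwS}{m^2}.$$
By \eqref{eq:three}, $\Ex h(a;p|C)\leq 97kS/m^2$. By \eqref{eq:one}, $\Ex\tc(p|C)\leq 194k^2S/m^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:unp}]
Fix $B$, $Q$, the sets $I_t$ and the messages as in Definition~\ref{def:unp}. Write $M_q$ for the tuple of messages selected by $q\in P^k$. Both parts use the fact that random bits $f_1,\dots,f_N$ and a random variable $M$ satisfy
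\begin{equation}\label{eq:bits}
\sum_{i=1}^N\big(1-H(f_i|M)\big)\leq N-H(f_1,\dots,f_N)+H(M).
\end{equation}

For the first part, define $f_q$, for every $q\in P^k$, to be the indicator of the event
$$q_1+\dots+q_k+\sum_{v\in B}v\in A.$$
If the entries of $q$ are distinct elements of $Q$, then $f_q=\varphi_A(B\cup q)$. Let $d=\lfloor L/k\rfloor$, and choose independent subspaces $U_1,\dots,U_k$ of $\F_2^L$ of dimension $d$. Partition $P^k$ into cosets of $U_1\times\dots\times U_k$. Within one coset the sums $q_1+\dots+q_k$ are distinct, so the $2^{dk}$ bits $f_q$ are independent and uniform. The tuples of this coset select at most $T\,2^{7dk/8}$ messages altogether. Apply \eqref{eq:bits} with $M$ the collection of these messages. Since $dk\geq L-k$ and $\kappa=L/16$, the average of $1-H(f_q|M_q)$ over the coset is at most
$$T\,2^{\kappa+1-dk/8}\leq 2T\,2^{k/8}m^{-1/16}.$$
The same bound therefore holds for the average over $P^k$. The terms are non-negative, and at least $(m/2)^k$ tuples consist of distinct elements of $Q$. So the average over those tuples is larger by a factor of at most $2^k$. It is at most $m^{-1/20}$, because $T$ and $2^k$ are bounded by fixed powers of $\log m$.

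For the second part, consider the $N=\binom{|Q|}{k}\geq(m/(2k))^k$ bits $\varphi(B\cup X)$, where $X$ runs over the $k$-subsets of $Q$. Every value of this vector of bits has probability at most $2^{m-N}$, so its entropy is at least $N-m$. Let $M$ be the collection of all messages. Since $\kappa=kL/16$,
$$H(M)\leq T\,m^{7k/8}\,2^{\kappa+1}=2T\,m^{15k/16}.$$
By \eqref{eq:bits}, the average of $1-H(\varphi(B\cup q)|M_q)$ is at most
\[
\big(m+2T\,m^{15k/16}\big)\,(2k/m)^k\leq 3T\,\big(2k\,m^{-1/16}\big)^k\leq m^{-1/20}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} B. Applebaum and B. Arkis. On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate. In {\em TCC 2018}.

\bibitem{AARV} B. Applebaum, B. Arkis, P. Raykov, and P. N. Vasudevan. Conditional disclosure of secrets: amplification, closure, amortization, lower-bounds, and separations. In {\em CRYPTO 2017}.

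\bibitem{AN} B. Applebaum and O. Nir. Upslices, downslices, and secret-sharing with complexity of $1.5^n$. In {\em CRYPTO 2021}.

\bibitem{BGKL} L. Babai, A. G\'al, P. G. Kimmel, and S. V. Lokam. Communication complexity of simultaneous messages. {\em SIAM Journal on Computing}, 33, 2003.

\bibitem{Bei} A. Beimel. Secret-sharing schemes: a survey. In {\em Coding and Cryptology (IWCC 2011)}.

\bibitem{BO} A. Beimel and I. Orlov. Secret sharing and non-Shannon information inequalities. {\em IEEE Transactions on Information Theory}, 57, 2011.

\bibitem{BE} A. Ben-Efraim. Secret-sharing matroids need not be algebraic. arXiv:1403.6363, 2014.

\bibitem{BGK} A. Bogdanov, S. Guo, and I. Komargodski. Threshold secret sharing requires a linear size alphabet. In {\em TCC 2016-B}.

\bibitem{BD} E. F. Brickell and D. M. Davenport. On the classification of ideal secret sharing schemes. {\em Journal of Cryptology}, 4:123--134, 1991.

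\bibitem{CDGV} R. M. Capocelli, A. De Santis, L. Gargano, and U. Vaccaro. On the size of shares for secret sharing schemes. {\em Journal of Cryptology}, 6, 1993.

\bibitem{CCX} I. Cascudo, R. Cramer, and C. Xing. Bounds on the threshold gap in secret sharing and its applications. {\em IEEE Transactions on Information Theory}, 59, 2013.

\bibitem{CT} T. M. Cover and J. A. Thomas. {\em Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem{Cs96} L. Csirmaz. The dealer's random bits in perfect secret sharing schemes. {\em Studia Scientiarum Mathematicarum Hungarica}, 32, 1996.

\bibitem{Cs97} L. Csirmaz. The size of a share must be large. {\em Journal of Cryptology}, 10:223--231, 1997.

\bibitem{Cuff} P. Cuff. Distributed channel synthesis. {\em IEEE Transactions on Information Theory}, 59, 2013.

\bibitem{GKW} R. Gay, I. Kerenidis, and H. Wee. Communication complexity of conditional disclosure of secrets and attribute-based encryption. In {\em CRYPTO 2015}.

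\bibitem{ISN} M. Ito, A. Saito, and T. Nishizeki. Secret sharing scheme realizing general access structure. In {\em IEEE Globecom 1987}.

\bibitem{LS} K. G. Larsen and M. Simkin. Secret sharing lower bound: either reconstruction is hard or shares are long. In {\em SCN 2020}.

\bibitem{PR} T. Pitassi and R. Robere. Lifting Nullstellensatz to monotone span programs over any field. In {\em STOC 2018}.

\bibitem{SV} A. Sahai and S. Vadhan. A complete problem for statistical zero knowledge. {\em Journal of the ACM}, 50, 2003.

\bibitem{Sey} P. D. Seymour. On secret-sharing matroids. {\em Journal of Combinatorial Theory, Series B}, 56, 1992.

\bibitem{Wil} C. Williamson. Secret sharing at the Shannon ceiling. arXiv:2608.17047, 2026.

\bibitem{Wyn} A. D. Wyner. The common information of two dependent random variables. {\em IEEE Transactions on Information Theory}, 21, 1975.

\end{thebibliography}

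\end{document}
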